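\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\cone}{cone}
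\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Algebraic $K$-theory and Maslov class rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gauss map of a Lagrangian submanifold of $\C^n$ defines Maslov classes $\mu_1,\mu_5,\mu_9,\dots$. We determine all the restrictions which embeddedness places on these classes for tori. Every Lagrangian torus carries a loop of positive area and Maslov index two whose contraction with each higher Maslov class vanishes, and there is no further condition. Monotonicity is not assumed. The restrictions are detected by the algebraic $K$-theory of a sheaf which we associate to the product of the torus with a circle.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Lagrangian immersions obey an $h$-principle, so their Gauss maps are constrained only by topology. Viterbo \cite{vi} and Polterovich \cite{po} found that the Gauss map of an embedded Lagrangian torus is subject to further constraints. This phenomenon, Maslov class rigidity, has since been studied by many methods, including the action selectors of Kerman \cite{ke}. These results concern the first of an infinite sequence of characteristic classes. Here we solve the rigidity problem for the whole sequence, in the original setting of tori in $\C^n$.

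Let $L\to\C^n=T^*\R^n$ be a Lagrangian immersion. The form $p\,dq$ defines its area class $\lambda\in H^1(L;\R)$, and its tangent planes define the stable Gauss map $L\to U/O$. The ring $H^*(U/O;\Q)$ is an exterior algebra on primitive classes
$$\mu_1,\ \mu_5,\ \mu_9,\ \dots,\qquad \deg\mu_{4k+1}=4k+1,$$
which we scale to be integral. Their pullbacks to $L$ are the {\bf Maslov classes} of $L$, \cite{fuks}. They determine the stable Gauss map up to rational homotopy. We take $\mu_1$ to be the usual Maslov class, with the sign for which a circle in $\C$ of positive area has index $2$. The classes which occur for immersed tori were computed by Audin in \cite{au1}.

The cohomology of a torus is an exterior algebra, so each $v\in H_1(L;\Z)$ defines a contraction $\iota_v\colon H^j(L)\to H^{j-1}(L)$. We prove the following.

\begin{Theorem}\label{main}
For every embedded Lagrangian torus $L\subset\C^n$ there is a class $v\in H_1(L;\Z)$ such that
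\begin{equation}\label{cond}
\lambda(v)>0,\qquad \mu_1(v)=2,\qquad \iota_v\,\mu_{4k+1}=0\quad\text{for all }k\ge1.
\end{equation}
\end{Theorem}

The existence of a class with $\mu_1(v)=2$ is Audin's conjecture \cite{au2}, which was proved, together with the positivity of the area, by Cieliebak and Mohnke \cite{cm}. The new assertion is the third one. It says that all the higher Maslov classes are pulled back from the quotient of $L$ by a circle of Maslov index two. For instance, the top class $\mu_n$ of a Lagrangian torus of dimension $n=4k+1\geq5$ must vanish.

\medskip
\noindent{\bf Completeness of the restrictions.} Together with a construction from \cite{alp}, Theorem \ref{main} gives a classification.

\begin{Theorem}\label{class}
A Lagrangian immersion $\T^n\to\C^n$ has the same area class and the same Maslov classes as some Lagrangian embedding if and only if there is a class $v\in H_1(\T^n;\Z)$ which satisfies \eqref{cond}.
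\end{Theorem}

\begin{proof}
Necessity is Theorem \ref{main}. Given $v$, write $\T^n=\T^{n-1}\times S^1$, where $H_1(\T^{n-1})=\ker\mu_1$ and $[S^1]=v$. In the standard framing, the differential of the immersion is a map $\T^n\to GL_n(\C)$. Its restriction to $\T^{n-1}$ compresses into $GL_{n-1}(\C)$. By the Gromov--Lees theorem \cite{em}, this restriction is realized by an exact Lagrangian immersion $g\colon\T^{n-1}\to\C^{n-1}$.

For generic $g$, the Legendrian lift to $\C^{n-1}\times\R\subset\C^n$ is an embedded exact isotropic torus. It is isotropically regularly homotopic to $g\times0$, and this trivializes its symplectic normal bundle. A neighborhood of it is therefore modeled on $T^*\T^{n-1}\times\C$. For small $c>0$, take in this model the product of the graph of a closed form of class $c\lambda|_{\T^{n-1}}$ with a circle of area $c\lambda(v)$. After rescaling, this embedded torus has area class $\lambda$. Its Gauss map is homotopic to that of $g\times S^1$, so by \eqref{cond} it has the required Maslov classes.
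\end{proof}

\medskip
\noindent{\bf Totally real tori.} The new restrictions follow neither from Audin's conjecture nor from differential topology.

\begin{Theorem}\label{real}
For each $n\ge5$ there are infinitely many regular homotopy classes of Lagrangian immersions $\T^n\to\C^n$ which have minimal Maslov number two and can be deformed to embeddings through totally real immersions, but which contain no Lagrangian embedding.
\end{Theorem}

\begin{proof}
Let $D\colon\T^n\to U(n)$ be the differential of a product torus, for which $\mu_1=2\sum d\theta_j$. Let $h\colon\T^n\to U(n)$ be the composition of $(\sum\theta_j,\theta_2,\dots,\theta_5)\colon\T^n\to\T^5$, a map $\T^5\to S^5$ of degree one, and a nonzero even element of $\pi_5U(n)=\Z$. Take a Lagrangian immersion whose differential is homotopic to $Dh$. It has $\mu_5\neq0$ and $\mu_1\wedge\mu_5=0$. For an embedding, \eqref{cond} would give $\iota_v(\mu_1\wedge\mu_5)=2\mu_5$, a contradiction.

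The Stiefel manifold of $n$-frames in $\R^{2n}$ is $(n-1)$-connected, and for $n=5$ its fifth homotopy group is $\Z/2$. Hence $Dh$ is homotopic to $D$ through real monomorphisms, and Gromov's $h$-principle for totally real embeddings \cite{em} applies.
\end{proof}

\begin{Remark}
The regular homotopy class of a Lagrangian immersion of $\T^n$ also has components in degrees $4k+3$, which are defined using a framing. They are not rational invariants of the Gauss map, and we do not determine which of them occur for embeddings.
\end{Remark}

\subsection{Maslov class rigidity in degree one}

Viterbo's bound $n+1$ for the minimal Maslov number of a torus was extended in \cite{ke} to displaceable tori in closed symplectically aspherical manifolds. Audin's conjecture was established for monotone tori in \cite{bu} and for monotone aspherical Lagrangians in \cite{da}. Fukaya \cite{fu} and Irie \cite{ir} used string topology to treat all aspherical spin Lagrangians in $\C^n$, and Li \cite{li1,li2} has recently taken this approach beyond the aspherical case. We know of no earlier symplectic restriction on the higher Maslov classes of tori in $\C^n$.

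Our proof uses sheaves in place of holomorphic discs. It starts from Guillermou's doubling construction \cite{gu}, which Asano and Ike \cite{ai} adapted to rational Lagrangians up to the length of the first Reeb chord; see also \cite{ik,kps}. We continue the doubled sheaf across the chords until it is obstructed. With suitable coefficients the obstruction is invertible, and the family closes up to a sheaf for the product of $L$ with a circle. The monodromy $w$ around this circle plays the role of the disc potential, although we neither prove nor use such an identification. The class $v$ is a leading exponent of $w$.

\subsection{Gauss maps and algebraic $K$-theory}

The existence of this sheaf forces a relation in the $K$-theory of a field of rational functions. Its terms are Milnor symbols multiplied by Maslov classes, with universal coefficients $c_k\in K_{4k+1}(\Z)\otimes\Q$. The idea of a characteristic cycle with values in a $K$-theory spectrum is due to Beilinson \cite{be}.

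The closest earlier result is that of Abouzaid, Courte, Guillermou and Kragh \cite{acgk}. They use a theorem of B\"okstedt \cite{bok} to show that the stable Gauss map of a closed exact Lagrangian in a cotangent bundle vanishes on homotopy groups. The corresponding input here is that $c_k\ne0$, which we prove directly. Our computation is inspired by the torsion of circle bundles \cite{igk,agi} and by Soul\'e's cyclotomic elements \cite{so}. For higher torsion invariants of Legendrians, see also \cite{agis}.

\subsection{Organization}
Section 2 collects the required facts from microlocal sheaf theory. The sheaf associated to a Lagrangian torus is built in Section 3. In Section 4 we define a $K$-theoretic obstruction to the existence of sheaves and express it through Maslov classes. Section 5 shows that its coefficients are nonzero, and Section 6 contains the proof of Theorem \ref{main}.

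\section{LEGENDRIAN SUBMANIFOLDS AND SHEAVES}

Let $Q$ be a real analytic manifold, and let $Y$ be $Q\times\R$ or $Q\times\R/\Z$, with last coordinate $t$. We identify $(q,p,t)$, for $(q,p)\in T^*Q$, with the codirection $dt-p\,dq$ on $Y$. All Legendrians lie in this open part of the cosphere bundle. For a Legendrian immersion $\Lambda$, let $\pi\colon\Lambda\to Y$ be the front projection and let $\xi$ be the virtual bundle $T\Lambda-TQ$. It is pulled back from $U/O$ by the stable Gauss map. Translation by $c$ in $t$ is denoted by $T_c$.

We call $\Lambda$ {\bf tame} if it is real analytic and its projection to $Q$ has finite multiplicity at every point. Function germs of infinite multiplicity have infinite codimension. So, by jet transversality and analytic approximation, any Legendrian immersion becomes tame after a small perturbation. Likewise, the trace of a regular homotopy between two tame immersions can be made tame without changing these two.

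\subsection{Standard facts}
We work in stable $\infty$-categories of sheaves of modules over a dg ring $\fb$, with no boundedness assumption, and $\Hom$ denotes the complex of morphisms. We write $\MS(F)$ for the microsupport of $F$ with the zero section removed. The general references are \cite{ks,gu,ns,kl}.

\smallskip
{\bf (S1)} (\cite[Part 10]{gu}, \cite{jin,ns}) A Legendrian $\Lambda$ carries a locally constant sheaf of categories $\msh_\Lambda$ with stalk $\Mod(\fb)$, whose morphisms are given by $\mu hom$. Its objects are local systems twisted by $\mu_1$, which acts by shifts, and by $w_2(\xi)$. If $\Lambda$ is properly embedded, there is a colimit preserving microlocalization functor $\fm$ from sheaves with microsupport in $\Lambda$ to $\msh_\Lambda(\Lambda)$. These constructions commute with transverse pullback.

An object over $\Z$ is {\bf simple} if its microstalks are shifts of $\Z$. Simple objects exist exactly when the Gauss map lifts to the $2$-connected cover of $U/O$. On a connected $\Lambda$, any two differ by a shift and a local system of signs.

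\smallskip
{\bf (S2)} (\cite[Chapter 8]{ks}, \cite[\S4]{gps}) If $\Lambda$ is tame and properly embedded, a sheaf with microsupport in $\Lambda$ is weakly constructible. On a connected $Y$, its stalks lie in the thick subcategory generated by any one stalk and the microstalks.

\smallskip
{\bf (S3)} (\cite{gks}) Consider an isotopy of compact embedded Legendrians, parametrized by an interval $I$. Restriction to a slice is an equivalence from sheaves on $Y\times I$ with microsupport in the trace to sheaves on $Y$ with microsupport in the corresponding Legendrian.

\smallskip
{\bf (S4)} (\cite[\S5.2, \S5.4]{ks}, \cite{kl}) Let $G$ be a sheaf on $Y\times I$, and let $\upsilon$ be the coordinate dual to $u\in I$. If $\upsilon\le0$ on $\MS(G)$, there are natural continuation maps $G_u\to G_{u'}$ for $u\le u'$, also with parameters. In particular, there are maps $F\to T_cF$ for $c\ge0$ if $\MS(F)\subset\Lambda$. Suppose that $E$ has compact support and that no covector in $\MS(G)$ has $Y$-component equal to zero or in $\MS(E)$. Then the continuation maps induce isomorphisms on $\Hom(E,\cdot)$.

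\smallskip
{\bf (S5)} (The Sato--Sabloff triangle, \cite{kl}, \cite[Part 11]{gu}) Let $E$ and $F$ have compact support and microsupport in a compact, embedded, tame Legendrian. For small $c>0$, the map $\Hom(E,F)\to\Hom(E,T_cF)$ is an isomorphism, and there is an exact triangle
$$\Hom(E,T_{-c}F)\to\Hom(E,F)\to\Hom(\fm E,\fm F).$$

\subsection{Local structure and doubling}
The next lemma is a form of the refined microlocal cut-off lemma. We include a proof because we need it for general coefficients.

\begin{Lemma}\label{local}
Let $\Lambda$ be tame and properly embedded, and let $\pi^{-1}(y)=\{x_1,\dots,x_r\}$. Near $y$ there are $\Z$-sheaves $P_i$ with perfect stalks, where $P_i$ is simple along the branch of $\Lambda$ through $x_i$ and has no other microsupport, with the following property. For every germ $G$ at $y$ with $\MS(G)\subset\Lambda$, the module $M_i=\sHom(P_i,G)_y$ is the microstalk of $G$ at $x_i$, and the evaluation map $\bigoplus_iP_i\otimes M_i\to G$ has constant cone.
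\end{Lemma}

\begin{proof}
Each branch carries a simple sheaf near $y$, \cite[\S10.2]{gu}. After modifying it by a constant sheaf, we may assume by (S2) that its stalks are perfect. Write $D'P=\sHom(P,\Z)$, and replace $P_i$ by the fiber of its natural map to the constant sheaf $((D'P_i)_y)^\vee$. Then $(D'P_i)_y=0$. Sato's triangle
$$D'P_i\otimes G\to\sHom(P_i,G)\to\pi_*\big(\mu hom(P_i,G)|_\Lambda\big)$$
now identifies $M_i$ with the microstalk. By weak constructibility, $M_i$ is also the complex of sections of $\sHom(P_i,G)$ over any small ball, so the evaluation map is defined near $y$. Its cone has zero microstalks and is therefore constant.
\end{proof}

Thus the category of germs at $y$ has a semiorthogonal decomposition into the constant sheaves and the stalk of $\pi_*\msh_\Lambda$. It follows that $\pi_*\msh_\Lambda$ is the sheafified quotient of sheaves with microsupport in $\Lambda$ by local systems, as in \cite{ns}.

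Set $u_+=\max(u,0)$ and $u_-=\min(u,0)$. For a locally defined sheaf $F$ with $\MS(F)\subset\Lambda$, consider the germs along $Y\times\{0\}\subset Y\times\R_u$ given by
\begin{equation}\label{double}
W^+F=\fib(F\to T_{u_+}F),\qquad W^-F=\cone(T_{u_-}F\to F).
\end{equation}
Here and below, a sheaf on $Y$ is also viewed as a sheaf which is constant in $u$. The functors $W^\pm$ are exact and local, and they kill local systems. So they factor through $\pi_*\msh_\Lambda$. For compact $\Lambda$ and $\cA\in\msh_\Lambda(\Lambda)$ we obtain sheaves $W^\pm\cA$ on some $Y\times(-\epsilon,\epsilon)$, supported near the front. These are Guillermou's doubles. By construction, there are natural maps $W^+\fm F\to F\to W^-\fm F$.

\section{A SHEAF FOR THE PRODUCT OF $L$ WITH A CIRCLE}

In this section the coefficients are $\Q$ and $Y=\R^n\times\R/\Z$. Let $L\subset\C^n$ be an embedded Lagrangian torus with integral area class, whose Legendrian lift $\Lambda\subset\C^n\times\R/\Z$ is tame. Since $L$ is embedded, $T_c\Lambda$ is disjoint from $\Lambda$ for $c\notin\Z$. For $c\in\Z$, the map $T_c$ is the identity.

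Let $\tau$ be dual to $t$. Let $\Lambda^0$ and $\Lambda^1$ be the traces of the isotopies $u\mapsto\Lambda$ and $u\mapsto T_u\Lambda$. They are disjoint, because $\upsilon=0$ on the first and $\upsilon=-\tau$ on the second. By a {\bf family} over an open interval $I$ we mean a sheaf $G$ on $Y\times I$ with $\MS(G)\subset\Lambda^0\cup\Lambda^1$ which vanishes for large $|q|$. Its microlocalizations along the two traces are constant in $u$ and define objects $\fm^0G$ and $\fm^1G$ of $\msh_\Lambda(\Lambda)$. The {\bf limit} of $G$ at an endpoint of $I$ is the restriction there of $j_*G$, where $j$ is the inclusion of $Y\times I$ in $Y\times\R$.

\subsection{Crossing an integer}

\begin{Lemma}\label{cross}
Let $G$ be a family over $(-1,0)$, with limit $H$ at $0$.
\begin{enumerate}
\item[(i)] We have $\MS(H)\subset\Lambda$. There is a natural map $G\to H$, and its microlocalization fits into a natural exact triangle
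$$\fm^0G\to\fm H\to\fm^1G.$$
\item[(ii)] A section $\sigma\colon\fm^1G\to\fm H$ determines an extension $G^\sigma$ of $G$ to a family over $(-1,1)$. Over $(0,1)$ there is a map $H\to G^\sigma$ for which the composition $\fm^0G\to\fm H\to\fm^0G^\sigma$ is an isomorphism.
\item[(iii)] A morphism of families over $(-1,0)$ which commutes up to homotopy with given sections extends over $(-1,1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Step 1.} By \cite[Theorem 6.3.1]{ks}, the functor $j_*$ adds only nonnegative multiples of $-du$ to the closure of the microsupport, and $j_!$ adds only nonnegative multiples of $du$. In particular, $\MS(H)\subset\Lambda$ by \cite[Corollary 6.4.4]{ks}. Let $\overline G$ be the pullback of $j_*G$ by $u\mapsto u_-$. The triangles
$$H\boxtimes\Q_{(0,1)}\to\overline G\to j_*G,\qquad j_!G\to\overline G\to H\boxtimes\Q_{[0,1)}$$
show, respectively, that $\upsilon\le0$ and $\upsilon\ge-\tau$ on $\MS(\overline G)$. Hence $\MS(\overline G)\subset\Lambda^0\cup\Lambda^1\cup\Sigma$, where $\Sigma$ consists of the covectors over $u=0$ with $Y$-component in $\Lambda$ and $-\tau\le\upsilon\le0$. Continuation gives a map $\overline G\to H$ which is an isomorphism for $u\geq0$.

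\emph{Step 2.} Call a sheaf $N$ on $Y\times(-\epsilon,\epsilon)$ \emph{thin} if it vanishes for $u\ge0$ and for large $|q|$, and $\MS(N)\subset\Lambda^0\cup\Lambda^1\cup\Sigma$. Since $du\notin\MS(N)$, a thin sheaf satisfies $N=j_*j^*N$. We claim that for every family $E$ over $(-\epsilon,0)$, microlocalization is an isomorphism
\begin{equation}\label{thin}
\Hom(E,j^*N)\cong\Hom(\fm^0E,\fm^0N).
\end{equation}
By (S3), the left side is $\Hom(E_u,N_u)$ for any $u<0$. Fix $u<u'<0$ and a small $c>0$. For $s\in[u,u']$, the microsupport of $T_cN_s$ misses $\Lambda\cup T_u\Lambda$. So (S4) and (S5) show that continuation identifies $\Hom(E_u,N_u)$ with $\Hom(E_u,N_{u'})$. The microsupports of $E_u$ and $N_{u'}$ meet only along $\Lambda$. By (S5), the fiber of \eqref{thin} is therefore $\Hom(E_u,T_{-c}N_{u'})$. Now (S4) applies to $T_{-c}N_s$ for all $s\ge u'$, and $N_s=0$ for $s\ge0$. This proves the claim.

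The sheaf $N=\cone(\overline G\to H)$ is thin. So is $W^-\cA$, where $\cA=\fm^0N$. By \eqref{thin}, there is an isomorphism $N\cong W^-\cA$ under which $H\to N$ becomes the composition $H\to W^-\fm H\to W^-\cA$. By \eqref{double}, $\fm^1G=\fm^1N[-1]=\cA$. This proves (i).

\emph{Step 3.} The sheaf $W^+\cA$ is extended by zero from $\{u>0\}$, where $\overline G=H$. So the map $W^+\cA\to W^+\fm H\to H$ defined by $\sigma$ lifts uniquely to $\overline G$. Let $G^\sigma$ be the cone of the lift. It equals $G$ for $u<0$, and near $u=0$ it is the total complex of
\begin{equation}\label{tot}
W^+\cA\to H\to W^-\cA.
\end{equation}

We must check that its microsupport lies in $\Lambda^0\cup\Lambda^1$, which is a local question on $Y$. By Lemma \ref{local}, $\sigma$ is locally the microlocalization of a map $F\to H$ with $\fm F=\cA$. Since $\sigma$ is a section, this gives a map from the complex $W^+\cA\to F\to W^-\cA$ to \eqref{tot} which is the identity on the outer terms. By \eqref{double}, the total complex of the former is $T_uF$, whose microsupport lies in $\Lambda^1$. The cone of the map is the constant family $\cone(F\to H)$, whose microsupport lies in $\Lambda^0$. Thus $G^\sigma$ is a family, and by (S3) it extends over $(-1,1)$.

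For $u>0$ we have $G^\sigma=\cone(W^+\cA\to H)$ and $\fm^0G^\sigma=\cone(\sigma)$, which completes (ii). A morphism as in (iii) gives a homotopy commutative square between the maps $W^+\cA\to\overline G$, and hence a morphism of their cones.
\end{proof}

Since $T_1$ is the identity, the lemma applies at every integer.

\subsection{Generic coefficients}
Let $\Gamma=H_1(L;\Z)$, and write $z^g$ for the basis elements of $\Q[\Gamma]$. As $w_2(L)=0$, (S1) identifies $\msh_\Lambda(\Lambda)$ with the category of dg modules over $\Q[\Gamma]$, where $z^g$ has degree $\mu_1(g)$ up to a universal sign. Let $\Phi$ be the graded field obtained by inverting all nonzero homogeneous elements of $\Q[\Gamma]$, and let $\F=\Phi^0$ be its part of degree zero. Since $\Phi$ is a localization and $\mu_1$ is even,
\begin{equation}\label{even}
\Ext^*(\Phi,\Phi)=\Phi\quad\text{is concentrated in even degrees.}
\end{equation}
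Let $\vartheta$ be the automorphism of $\Phi$ with $\vartheta(z^g)=2^{\lambda(g)}z^g$.

\begin{Proposition}\label{sheaf}
There is a round circle $C\subset\C$ whose area $a$ is a positive integer, and a compactly supported sheaf $F$ on $\R^{n+1}\times\R/\Z$ with microsupport in a Legendrian lift $\Lambda'$ of $L\times C$, such that:
\begin{enumerate}
\item[(i)] the restriction of $\fm F$ to $L\times\{pt\}$ is $\Phi$;
\item[(ii)] the resulting homomorphism $H^0\End(F)\to\F$ is surjective;
\item[(iii)] the loop $C$ acts on $H^*(\fm F)=\Phi$ as multiplication by a unit $w$ of Maslov degree two, and $\vartheta(w)=2^aw$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By (S3), $W^+\Phi$ defines a family $G$ over $(0,1)$ with $\fm^0G=\Phi$ and $\fm^1G=\Phi[-1]$. Its limit at $0$ is zero. Suppose that $G$ has been extended over $(0,i)$, with limit $H_i$ at $i$. The triangle of Lemma \ref{cross} has a connecting class in $\Ext^2(\Phi,\Phi)$. If this class is zero, we choose a section and extend $G$ over $(0,i+1)$.

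\emph{The process stops.} Otherwise we have maps $H_i\to G_{i+1/2}\to H_{i+1}$ for all $i$. Their colimit $H$ has compact support and microsupport in $\Lambda$. By Lemma \ref{cross}(ii), $\fm H\cong\Phi$. Let $\nu\colon H\to T_1H=H$ be the continuation map. By (S4) and (S5) there is an exact triangle
$$\End(H)\xrightarrow{\ \nu\ }\End(H)\to\End(\Phi).$$
By \eqref{even}, $\nu$ acts injectively on $H^0\End(H)$.

On the other hand, $\nu$ is nilpotent, by the argument of \cite{ta}. Indeed, $|p|$ is bounded on $L$ by some $\varrho$. So there are continuation maps from $H$ to its translates by all $(q,c)$ with $c\ge\varrho|q|$, and they are compatible with composition. Thus a high power of $\nu$ factors through a translate of $H$ whose support misses that of $H$. It follows that $H=0$, which contradicts $\fm H\cong\Phi$.

\emph{Closing up.} Let $a$ be the integer at which the process stops. The connecting class is then a nonzero homogeneous element of $\Phi$, so it is invertible and $\fm H_a=0$. Hence $H_a$ is locally constant with compact support, and $H_a=0$. The family $G$ over $(0,a)$ thus has limit zero at both ends.

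Let $C$ be the circle of area $a$ centered at the origin, let $r$ be its radius, and set $f(x)=\int_{-r}^x\sqrt{r^2-s^2}\,ds$. Define $F$ on $Y\times(-r,r)$ by
$$F_x=T_{-f(x)}G_{2f(x)}.$$
Its microsupport lies in the lifts of the products of $L$ with the semicircles $p_x=\pm f'(x)$. Since $2f(r)=a$ is an integer, these lifts close up to an embedded tame lift $\Lambda'$ of $L\times C$.

Because the limits vanish, the extensions $j_!F$ and $j_*F$ to $Y\times\R$ agree, and we denote them by $F$. Over each of $x=\pm r$, the estimates of \cite[Theorem 6.3.1]{ks} for these two extensions add multiples of $dx$ of opposite signs, while the $dx$-component of $\Lambda'$ is zero there. Hence $\MS(F)\subset\Lambda'$, and (i) holds.

\emph{Lifting morphisms.} Let $G$ and $\widetilde G$ be obtained by this process from objects isomorphic to $\Phi$. A morphism between these objects induces a morphism $\widetilde G\to G$ over $(0,1)$. At each integer, its failure to commute with the sections lies in $\Ext^0(\fm^1\widetilde G,\fm^0G)=\Ext^1(\Phi,\Phi)=0$. So it extends over $(0,a)$ by Lemma \ref{cross}(iii). This proves (ii).

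The action of the loop $C$ commutes with $\Q[\Gamma]$, so it is multiplication by a unit $w\in\Phi$, of Maslov degree $\mu_1(C)=2$. Let $\chi$ be the rank one local system on $\R/\Z$ with monodromy $2$. Tensoring with $\chi$ commutes with the process above, and it multiplies the microlocal monodromy of a loop $g$ in $\Lambda'$ by $2^{\lambda(g)}$. The morphism $\vartheta^{-1}\colon\Phi\otimes\chi\to\Phi$ therefore lifts to a morphism $F\otimes\chi\to F$, and so it commutes with the action of $C$. This gives $\vartheta^{-1}(2^aw)=w$, which proves (iii).
\end{proof}

We do not claim that $\F$ itself acts on $F$. The ring $H^0\End(F)$ may be noncommutative, and we will deal with this by d\'evissage in Section 6.

\section{A $K$-THEORY CLASS FOR LEGENDRIAN SUBMANIFOLDS}

Let $\cE$ be an essentially small thick subcategory of $\Mod(\fb)$, and let $K(\cE)$ be its connective $K$-theory spectrum. For the category of perfect complexes over a ring $R$ we write $K(R)$. We use the six operations for sheaves of spectra, \cite{vo}. On a manifold, equivalences of such sheaves can be detected on stalks.

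\subsection{The obstruction}
Let $\cK_\Lambda(\cE)$ be the sheafified $K$-theory of the objects of $\msh_\Lambda$ with microstalks in $\cE$. It is locally constant with stalk $K(\cE)$. Each such object $\cA$ defines a section $[\cA]$.

Suppose that $\Lambda$ is tame and properly embedded. Let $\cK'$ be the sheafified $K$-theory, on $Y$, of the sheaves with microsupport in $\Lambda$ and stalks in $\cE$. By Lemma \ref{local} and the additivity theorem, there is a fiber sequence
\begin{equation}\label{seq}
K(\cE)_Y\to\cK'\to\pi_*\cK_\Lambda(\cE)\xrightarrow{\ \partial\ }\Sigma K(\cE)_Y,
\end{equation}
where $K(\cE)_Y$ is the constant sheaf. For compact $\Lambda$ we obtain a class $\partial[\cA]\in H^1_c(Y;K(\cE))$.

\begin{Lemma}\label{defect}
Let $\Lambda$ be compact. Let $Z\subset Y$ be a closed, normally framed submanifold of codimension two which misses the front. Let $F$ be a sheaf on $Y\setminus Z$ with stalks in $\cE$ and $\MS(F)\subset\Lambda$, which vanishes outside a compact subset of $Y$. Near $Z$ it defines a local system on $Z\times S^1$, whose class has a component $\{F\}\in H^{-1}(Z;K(\cE))$. Then, up to sign, $\partial[\fm F]$ is the pushforward of $\{F\}$. In particular, $\partial[\fm F]=0$ if $Z$ is empty.
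\end{Lemma}

\begin{proof}
The section $[\fm F]$ is lifted to $\cK'$ by $[F]$ on $Y\setminus Z$, and by zero on a tubular neighborhood of $Z$. So $\partial[\fm F]$ is the Mayer--Vietoris coboundary of the difference of these lifts, which is the class of the local system.
\end{proof}

\subsection{Localization on $\Lambda$}
Since $\pi$ is proper and $\pi^!\Sigma K(\cE)_Y=S^\xi\wedge K(\cE)$, the map $\partial$ is adjoint to a map of locally constant sheaves on $\Lambda$,
$$\eps\colon\cK_\Lambda(\cE)\to S^\xi\wedge K(\cE).$$
We view $\eps[\cA]$ as a map from the Thom spectrum $\Lambda^{-\xi}$ to $K(\cE)$. For compact $\Lambda$,
\begin{equation}\label{push}
\partial[\cA]=\pi_!\,\eps[\cA],
\end{equation}
where $\pi_!$ is composition with the Pontryagin--Thom map from the one point compactification of $Y$ to $\Sigma\Lambda^{-\xi}$. We need three properties of $\eps$.

\emph{It is defined for all tame immersions.} Consider the poset of pairs $(V,U)$ of open sets $V\subset\Lambda$ and $U\subset Y$ such that $V$ is embedded and $\pi$ maps $V$ properly to $U$. Each pair gives a map $\eps$ over $V$. If $(V,U)\subset(V',U')$, then $V$ is open and closed in $V'\cap\pi^{-1}(U)$. The inclusion of sheaves with microsupport in $V$ among those with microsupport in $V'$ then induces a map of the sequences \eqref{seq} over $U$, functorially in the poset. The pairs with $V$ containing a given point are closed under intersection, and they exist because $\pi$ has discrete fibers. So they form a contractible poset, and the maps glue by descent.

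\emph{It is natural.} By construction, $\eps$ is compatible with local diffeomorphisms of $\Lambda$. It also commutes with pullback by a submersion $Y'\to Y$, and with restriction to a submanifold of $Q$ which is transverse to $\Lambda$. Indeed, for small pairs $(V,U)$ the pullback of sheaves gives a map of the sequences \eqref{seq}, and transversality identifies the bundles $\xi$.

\emph{It is linear.} Tensoring $\Z$-sheaves with objects of $\cE$ is compatible with \eqref{seq}. Hence
\begin{equation}\label{linear}
\cK_\Lambda(\cE)=\cK_\Lambda(\Z)\otimes_{K(\Z)}K(\cE),\qquad\eps_\cE=\eps_\Z\otimes1.
\end{equation}

\subsection{The universal class}
Fix a finite complex $X$ with an $(n+2)$-connected map to the $2$-connected cover of $U/O$.

\begin{Proposition}\label{univ}
There is a map $\alpha\colon X^{-\xi}\to K(\Z)[\frac12]$ with the following property. Let $\Lambda$ be a tame Legendrian immersion of dimension at most $n+1$, with a simple object $\cS$. Then there is a map $\gamma\colon\Lambda^{-\xi}\to X^{-\xi}$, given by a fiberwise equivalence over a lift of the Gauss map, such that $\eps[\cS]=\alpha\circ\gamma$ after inverting $2$.
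\end{Proposition}

\begin{proof}
For large $M$, thicken $X$ to an open $M$-manifold $\Lambda_X$ whose tangent bundle is the pullback of the tautological bundle of $U(M)/O(M)$. By the $h$-principle for Legendrian immersions \cite{em}, there is a tame immersion $\Lambda_X\to J^1\R^M$ with the given Gauss map. Choose a simple object $\cS_X$ on it and set $\alpha=\eps[\cS_X]$. By naturality, we may increase $M$ by taking products with $\R$.

Now let $\Lambda$ be given. If $Y=Q\times\R/\Z$, pull $\Lambda$ back by the submersion $Y\times\R\to Y$, $(q,t,t')\mapsto(q,t+t')$. This gives a tame immersion in $J^1Y$ with the same stable Gauss map. So we may assume that $Y=Q\times\R$. Next, pull back to a tubular neighborhood of $Q$ in $\R^M$. We may then assume that $\Lambda$ is an open $M$-manifold immersed in $J^1\R^M$, of homotopy dimension at most $n+1$.

By (S1), the Gauss map lifts to a map $\Lambda\to\Lambda_X$, and this lift is covered by an isomorphism of tangent bundles. By the Smale--Hirsch theorem for open manifolds, it is homotopic to an analytic local diffeomorphism $e$. The given immersion and the composition of $e$ with $\Lambda_X\to J^1\R^M$ are formally homotopic. They are therefore joined by a regular homotopy, which we take to have tame trace.

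The object $e^*\cS_X$ extends over the trace. Let $\cS'$ be its restriction to the other end. By naturality, $\eps[\cS']$ is the pullback of $\alpha$. Finally, on each component $\cS$ differs from $\cS'$ by a shift and a local system of signs. The shift contributes a sign, which we absorb into $\gamma$. The class of the local system is pulled back from $\R P^\infty$, so it equals $1$ after inverting $2$.
\end{proof}

By Borel's theorem \cite{bo}, $K_j(\Z)\otimes\Q$ vanishes unless $j=0$ or $j=4k+1\ge5$. For $j\ne1$ it equals $K_j(\Q)\otimes\Q$, \cite{we}. The bundle $\xi$ is orientable over $X$. So, rationally, $\alpha$ is a sum of classes $\alpha_j\in H^j(X;K_j(\Z)\otimes\Q)$, and for $5\le4k+1\le n$ we have
\begin{equation}\label{coeff}
\alpha_{4k+1}=c_k\,\mu_{4k+1}+(\text{a polynomial in }\mu_5,\dots,\mu_{4k-3}),
\end{equation}
with $c_k\in K_{4k+1}(\Z)\otimes\Q$.

\section{A SPECIAL LEGENDRIAN OVER A LENS SPACE}

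\begin{Proposition}\label{nonzero}
For $5\le4k+1\le n$, the coefficient $c_k$ is nonzero.
\end{Proposition}

We will find Legendrians of dimension $4k+2$ whose obstruction classes have arbitrarily large order. Let $m\ge9$ be a power of $3$. The splitting field of $x^3-3$ is not abelian, so $3$ is not a cube in the $m$-th cyclotomic field. By Chebotarev's theorem, there is a prime $\ell\equiv1\pmod m$ such that $3$ is not a cube in the field $R=\Z/\ell$.

Let $C_m\subset U(1)$ be the cyclic group of order $m$, and let $B=S^{4k+1}/C_m$. Let $\cR$ be the direct image on $B$ of the constant sheaf $R$ on the sphere. The standard generator $g$ of $C_m$ acts on it. We have $\cR=\bigoplus_{j=0}^{m-1}\chi^j$, where $\chi$ is the local system of a faithful character, and $g$ acts on $\chi^j$ by $\zeta^j$ for a primitive $m$-th root of unity $\zeta\in R$.

\begin{Lemma}\label{lens}
There is a compact, embedded, tame Legendrian $\Lambda\subset J^1(B\times\R)$ with a simple object $\cS$, such that:
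\begin{enumerate}
\item[(i)] $\Lambda$ is the union of two open sets, on each of which the stable Gauss map is nullhomotopic;
\item[(ii)] for some $b\in R^\times$, the image of $\partial[\cS]$ in $H^1_c(B\times\R^2;K(R))=H^{-1}(B;K(R))$ is
$$\{b\}\pm\sum_{j=1}^{m-1}[\chi^j]\cdot\{1-\zeta^j\}.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $s$ be the coordinate on $\R$. We construct $\Lambda$ together with a sheaf $F$ of $R$-modules as in Lemma \ref{defect}. The functions which define the front are understood to be perturbed generically, so that the Legendrian is smooth and embedded.

\emph{The region $s\le1$.} On the bundle $(S^{4k+1}\times\C)/C_m$ over $B$, consider the generating family
$$f_s(z)=|z|^{2m}+s\operatorname{Re}z^m+(1-2s)|z|^2,\qquad0\le s\le1.$$
Choose $h$ larger than all its critical values. Let $F$ be the sheaf with stalks $C^*(\{f_s\le t\};R)$ for $t<h$, extended by zero to $t\ge h$. It is the reduction of a simple $\Z$-sheaf. The function $f_0$ has a single critical point. So near $s=0$ the front has two sheets, and $F$ is constant between them. We close these sheets by a cusp in $\{s<0\}$.

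The function $f_1$ is Morse. It has a minimum on each ray where $z^m<0$, a saddle on each ray where $z^m>0$, and a local maximum at the origin. At $s=1$ the front thus consists, from bottom to top, of the minima $S_0$, the saddles $S_1$, the maximum $S_2$, and the sheet $S_h$ at height $h$. The first two are parametrized by the sphere and the last two by $B$. The sectors between the rays are invariant under the gradient flow, so each saddle flows down to the two adjacent minima. Hence $F$ is given there by the acyclic complex of local systems
\begin{equation}\label{morse}
\cR\xrightarrow{\ (1-g,\ \frac1m\operatorname{tr})\ }\cR\oplus R\xrightarrow{\ (\operatorname{tr},\,0)\ }R,
\end{equation}
where $\operatorname{tr}$ is the sum of the coordinates. The four terms correspond to $S_0$, $S_1$, $S_h$ and $S_2$. The stalk at height $t$ is the quotient complex spanned by the sheets at or below $t$.

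\emph{Handle slides.} For $s>1$ we continue the sheets as graphs. The same rule defines a sheaf as long as the differential increases heights. We lower $S_h$ below $S_2$. Keeping it between $S_0$ and $S_2$, we then move it below $S_1$ and back above $S_1$.

A change of basis of $\cR\oplus R$ which differs from the identity by a height increasing map induces an isomorphism of sheaves whose microlocalization is the identity. We make such changes before, between and after the two crossings, on the summand $\chi^0\oplus R$. The matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ is a product of three elementary matrices of alternating types. So we can turn \eqref{morse} into the direct sum of an isomorphism $\psi\colon\cR\to\cR$ from $S_0$ to $S_1$ and an isomorphism $R\to R$ from $S_h$ to $S_2$. Here $\psi=1-\zeta^j$ on $\chi^j$ for $j\neq0$.

\emph{Closing the front.} The sheaf of the first summand is obtained from a lower and an upper piece, neither of which depends on $\psi$, by gluing them with $\psi$ at a level $t_1$ between $S_0$ and $S_1$. We glue with $\psi$ for $s<s_1$ and with the identity for $s>s_1$. The result is a sheaf on the complement of $B\times\{(s_1,t_1)\}$, with monodromy $\psi^{\pm1}$ around this submanifold. We treat the second summand in the same way. Both differentials are now identities, and we close the pairs $(S_0,S_1)$ and $(S_h,S_2)$ by cusps.

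The handle slides and the regluing do not alter the microlocalization, and the cusps are defined over $\Z$. So $\fm F=\cS\otimes R$ for a simple object $\cS$. A small contact isotopy supported near $\Lambda$ makes $\Lambda$ tame, and it carries $F$ along by \cite{gks}. Lemma \ref{defect} now gives (ii), where $\{b\}$ collects the contributions of $\chi^0$ and of the second summand.

For (i), take a neighborhood of the part generated by $f_s$ and a neighborhood of the rest. A generating family trivializes the stable Gauss map, \cite[\S2]{acgk}. Each component of the rest deformation retracts into a region where $\Lambda$ is transverse to the vertical.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonzero}]
Set $d=4k+1$. Let $\beta$ be a generator of $\pi_2(BC_m;\Z/m)$, and view it in the mod $m$ homotopy of the ring spectrum $\Sigma^\infty_+BC_m$. The power $\beta^{2k}$ lifts to $\Sigma^\infty_+B$, since $B\to BC_m$ is $d$-connected. Compose its suspension with the Pontryagin--Thom map $\Sigma\Sigma^\infty_+B\to\Lambda^{-\xi}$ and with $\gamma$. This gives an element
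$$x_m\in\pi_d(X^{-\xi};\Z/m).$$

We first bound the order of $\alpha_*x_m$. The character $\chi$ defines a ring map $\Sigma^\infty_+BC_m\to K(R)$ which takes $\beta$ to a Bott element $\beta_R$. The map defined by $\chi^j$ takes $\beta$ to $j\beta_R$. By \eqref{push} and Lemma \ref{lens}(ii), the image of $\alpha_*x_m$ in $K_d(R;\Z/m)$ is
$$\pm\beta_R^{2k}\cdot\{\eta\},\qquad\eta=\prod_{j=1}^{m-1}(1-\zeta^j)^{j^{2k}}.$$
Modulo cubes, $\eta$ equals $\prod_{3\nmid j}(1-\zeta^j)=3$. So $\eta$ generates the cyclic group $R^\times/(R^\times)^m$ of order $m$. By Browder's theorem \cite{br}, multiplication by $\beta_R^{2k}$ is an isomorphism from this group to $K_d(R;\Z/m)$. Hence the order of $\alpha_*x_m$ is divisible by $m$.

Now let $\varphi\colon X^{-\xi}\to\Sigma^dH\Z^r$ be given by the products of the Thom class with those monomials of degree $d$ in $\mu_5,\mu_9,\dots$ which have at least two factors. By Lemma \ref{lens}(i), these monomials vanish integrally on $\Lambda$. So $\varphi_*x_m=0$.

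Suppose that $c_k=0$. Then, on the finitely generated group $\pi_d(X^{-\xi})$, the map $\alpha_*$ factors rationally through $\varphi_*$. So $N\alpha_*=\omega\circ\varphi_*$ for some integer $N>0$ and some homomorphism $\omega$ on $\Z^r$. Let $N'$ be the order of the torsion subgroup of $\pi_{d-1}(X^{-\xi})$. Then $N'x_m$ is the reduction of an integral class $y$, and $\varphi_*y$ is divisible by $m$. Hence so is $N\alpha_*y$, and $NN'\alpha_*x_m=0$. Since $N$ and $N'$ do not depend on $m$, this is false for large $m$.
\end{proof}

\section{PROOF OF THEOREM \ref{main}}

Assume first that $\lambda$ is rational. After rescaling $L$ and perturbing its Legendrian lift, we are in the setting of Section 3. Let $F$, $\Lambda'$, $a$ and $w$ be given by Proposition \ref{sheaf}.

The class $\mu_1/2$ defines a linear fibration of the torus $\Lambda'=L\times C$ over a circle. Let $T$ be a fiber. The projection $T\to L$ is an isomorphism, under which $g\in\Gamma$ corresponds to $g-\frac12\mu_1(g)[C]$. Since the Maslov classes are primitive, it identifies the classes $\mu_{4k+1}$ of $\Lambda'$, restricted to $T$, with those of $L$ for all $k\ge1$. By (S1) there is a simple object $\cS$ near $T$. Let $\rho$ be the rank one local system over $\F$ on $T$ with monodromy
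$$\rho(g)=z^g\,w^{-\mu_1(g)/2}\in\F^\times.$$

\begin{Lemma}\label{relation}
In $K_n(\F)\otimes\Q$ we have $\displaystyle\int_T\Big(\sum_j\alpha_j\Big)\cdot[\rho]=0$.
\end{Lemma}

\begin{proof}
Let $\fb$ be the truncation $\tau^{\le0}\End(F)$, so that $F$ is a sheaf of $\fb$-modules. By Proposition \ref{sheaf}(ii), $\F$ is a simple module over $H^0\fb$. Let $\cE$ be the category of $\fb$-modules for which each cohomology group is a finite iterated extension of copies of $\F$. The microstalks of $F$ lie in $\cE$, and by (S2) so do its stalks. Lemma \ref{defect} gives $\partial[\fm F]=0$. Integrating \eqref{push} over $\R^{n+1}\times\R/\Z$, we get
\begin{equation}\label{zero}
\int_{\Lambda'}\eps[\fm F]=0\quad\text{in }K_{n+1}(\cE).
\end{equation}

Let $\cE^-$, $\cE^+$ and $\cE^b$ be the subcategories of objects which are bounded above, bounded below, and bounded. Since $\fb$ lies in nonpositive degrees, its modules can be truncated. In particular, every map from an object of $\cE^-$ to one of $\cE^+$ factors through $\cE^b$, and $\cE^-/\cE^b\to\cE/\cE^+$ is an equivalence. The theorem of the heart \cite{ba} and Quillen's d\'evissage theorem \cite{we} show that restriction along $\fb\to\F$ induces an equivalence $K(\F)\simeq K(\cE^b)$. The localization sequence therefore gives a $K(\Z)$-linear map
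$$\delta\colon K(\cE)\to K(\cE/\cE^+)\simeq K(\cE^-/\cE^b)\to\Sigma K(\cE^b)\simeq\Sigma K(\F).$$
By \eqref{linear}, $\delta$ acts on sections of $\cK_{\Lambda'}$ and commutes with $\eps$.

To compute $\delta[\fm F]$, cut $\Lambda'$ open along $T$ and extend $\cS$ over the resulting cylinder. There $\fm F=\cS\otimes\cN$ for an untwisted local system $\cN$ with values in $\cE$. The object $\cS\otimes\tau^{\le0}\cN$ lifts the image of $\fm F$ from $\cE/\cE^+$ to $\cE^-$. Going once around the base circle shifts $\cS$ by two. So the lifts on the two sides of $T$ are truncations of $\cN|_T$ in degrees which differ by two.

The cohomology of $\cN$ is a shift of $\Phi$, which is alternately zero and one-dimensional over $\F$. The difference of the lifts is thus a single cohomology local system of $\cN|_T$. By Proposition \ref{sheaf} this is $\rho$, for a suitable choice of $\cS$. So, up to sign, $\delta[\fm F]$ is the pushforward of $[\cS]\cdot[\rho]$ from $T$ to $\Lambda'$. Applying $\delta$ to \eqref{zero} yields $\int_T\eps[\cS]\cdot[\rho]=0$, and Proposition \ref{univ} completes the proof.
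\end{proof}

Since $w$ has Maslov degree two, the lattice $\Gamma_0=\ker\mu_1\subset\Gamma$ has rank $n-1$, and $\F$ is the fraction field of $\Q[\Gamma_0]$. Order $\Gamma_0$ lexicographically with respect to a basis. Every nonzero homogeneous $f\in\Phi$ then has a leading term $c(f)z^{e(f)}$, with $c(f)\in\Q^\times$ and $e(f)\in\Gamma$. Set
$$v=e(w).$$
By Proposition \ref{sheaf}(iii), $\mu_1(v)=2$ and $\lambda(v)=a>0$. Moreover, $e(\rho(g))=P(g)$, where
$$P\colon\Gamma\to\Gamma_0,\qquad P(g)=g-\tfrac12\mu_1(g)v,$$
is the projection along $v$.

For a field $E$, the residue and specialization maps of the $x$-adic valuation on $E(x)$ are $K_*(E)$-linear, \cite[Chapter V]{we}. On an element $y_0+\{x\}y_1$, where $y_0$ and $y_1$ come from the valuation ring, they rationally return the reductions of $y_1$ and $y_0$. Applying them to one variable at a time, we obtain a $K_*(\Q)$-linear map
$$\operatorname{res}\colon K_*(\F)\otimes\Q\to K_*(\Q)\otimes{\textstyle\bigwedge^*}\Gamma_0\otimes\Q$$
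which satisfies
$$\operatorname{res}\{f_1,\dots,f_i\}=\prod_{j=1}^i\big(\{c(f_j)\}+e(f_j)\big).$$

The local system $\rho$ is a tensor product of local systems pulled back from circles. So $[\rho]$ takes the value $\pm\{\rho(g_1),\dots,\rho(g_i)\}$ on the homology class $g_1\wedge\dots\wedge g_i$, with a sign depending only on $i$. Apply $\operatorname{res}$ to Lemma \ref{relation}, and take the component with coefficients in $K_{4k+1}(\Q)\otimes\Q$, where $5\le4k+1\le n$. The groups $K_{2i}(\Q)$ are torsion for $i>0$. Hence the product of two of the constants $\{c(\rho(g_j))\}$ vanishes rationally, as does the product of one of them with any $\alpha_{4i+1}$. The component therefore reduces to
$$P_*\big([L]\cap\alpha_{4k+1}\big)=0.$$

The kernel of $P_*$ on $\bigwedge^*\Gamma\otimes\Q$ is the kernel of exterior multiplication by $v$, and Poincar\'e duality turns this multiplication into $\pm\iota_v$. Thus $\iota_v\alpha_{4k+1}=0$. Since $\iota_v$ is a derivation, formula \eqref{coeff}, Proposition \ref{nonzero} and induction on $k$ give $\iota_v\mu_{4k+1}=0$. For $4k+1>n$ there is nothing to prove. This establishes the theorem when $\lambda$ is rational.

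For a general torus we use a perturbation argument, as in \cite{vi,ke}. Let
$$V=\{v\in\Gamma\mid\mu_1(v)=2\text{ and }\iota_v\mu_{4k+1}=0\text{ for all }k\ge1\}.$$
Graphs of closed forms in a Weinstein neighborhood of $L$ realize all area classes near $\lambda$, and they have the same Maslov classes as $L$. By the rational case, every rational class near $\lambda$ is positive somewhere on $V$. In particular, $V$ is nonempty, so it is a coset $v_0+V_0$ of a sublattice $V_0$.

Suppose that $\lambda\le0$ on $V$. Then $\lambda|_{V_0}=0$ and $\lambda(v_0)\le0$. These two conditions are also satisfied by rational classes arbitrarily close to $\lambda$, and such classes are nowhere positive on $V$. This contradiction shows that some $v\in V$ has $\lambda(v)>0$, and the proof of Theorem \ref{main} is complete. \qed

\end{document}
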